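\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\newcommand{\Sp}{\mathbb S}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal E}

\title[Area rigidity of the hemisphere without spin]{Scalar curvature comparison and area rigidity of the $4$-dimensional hemisphere without spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(M^4,g)$ be a compact connected oriented manifold with mean convex boundary and scalar curvature at least $12$. We prove that every area non-increasing map of nonzero degree from $M$ to the round hemisphere is an isometry. No spin structure is assumed, and no bound on the distortion of lengths is imposed, in the interior or on the boundary. The theorem holds in a scaling invariant form, and it gives an area rigidity theorem for every smooth domain in the hemisphere. The proof builds an initial data set from the stress tensor of a section which minimizes the trace norm of its derivative, and then applies spectral flow on a stable marginally outer trapped hypersurface.
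\end{abstract}

\maketitle

\section{Introduction}

A lower bound on scalar curvature limits the size of a manifold, and the natural measure of size in this setting is area. Llarull \cite{Ll} proved that an area non-increasing map of nonzero degree from a closed connected spin manifold with $R_g\ge n(n-1)$ to the unit sphere $\Sp^n$, $n\ge3$, is an isometry. Listing \cite{Li} replaced the two metric assumptions by the scaling invariant inequality $R_g\ge n(n-1)\|\Lambda^2df\|$, where $\|\Lambda^2df\|$ is the pointwise area dilation, and Lott \cite{Lo} treated manifolds with boundary. These proofs use the Dirac operator. One of the main problems in Gromov's program \cite{Gr} is to decide whether the spin assumption is needed.

\begin{conjecture}\label{conj}
Llarull's theorem for area non-increasing maps holds without the spin assumption.
\end{conjecture}

When areas are replaced by lengths, variational methods have answered the question. Gromov \cite{Gr} proposed capillary surfaces as a tool for the Euclidean ball. Ko-Yao \cite{KY1} used them to prove the rigidity of weakly convex domains in $\R^3$ under the conditions $R_g\ge0$ and $H^2g\ge H_0^2g_{Eucl}$ on the boundary, with the stated aim of reaching manifolds which are not spin. In dimension $4$, the first in which oriented manifolds need not be spin, this was done by Cecchini-Wang-Xie-Zhu \cite{CWXZ} for the sphere, by Wang-Wang-Zhu \cite{WWZ} for the ball, and by Ko-Yao \cite{KY2} for convex domains. Wang-Wang-Xie-Zhu then treated strictly convex domains and spheres in all dimensions.

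\begin{thm}[\cite{WWXZ}]
Let $(M^n,g)$ be closed and connected, and let $f:M\to\Sp^n$ have nonzero degree. If $R_g\ge n(n-1)\|df\|^2$, then $f$ is an isometry up to a constant rescaling of $g$.
\end{thm}

In all of these works, a mean curvature or a contact angle is prescribed as a function of the comparison map, so the stability inequality contains its length dilation. An area non-increasing map may stretch one direction by an arbitrarily large factor, and this term cannot then be controlled. The area versions are recorded in \cite{WWXZ} as open in all dimensions $n\ge4$.

\begin{question}
Is there a sharp comparison theorem for manifolds with boundary which requires neither a spin structure nor any control of lengths?
\end{question}

We answer this in dimension $4$. Let $g_0$ be the round metric, $\Sp^4_+$ the closed upper hemisphere, and $\Sp^3$ the equator. Maps are smooth, and $H$ is the mean curvature with respect to the outward normal.

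\begin{thm}[Main Theorem]\label{main}
Let $(M^4,g)$ be a compact connected oriented manifold with $H\ge0$ on $\partial M$. Let $f:M\to\Sp^4$ map $\partial M$ to $\Sp^3$ with nonzero degree, and suppose that
\[
R_g\ge 12\,\|\Lambda^2df\|.
\]
Then $f$ is an isometry from $(M,cg)$ onto a hemisphere for some constant $c>0$. In particular, if $R_g\ge12$ and $f$ is area non-increasing, then $f$ is an isometry onto a hemisphere.
\end{thm}

\begin{rem}
Some assumption in the interior is necessary, by the counterexamples of Brendle-Marques-Neves \cite{BMN} to Min-Oo's conjecture. For spin $M$, the comparison follows from \cite{Ll,Li} by doubling. To our knowledge, Theorem \ref{main} is the first sharp form of Llarull's theorem for area non-increasing maps which allows $4$-manifolds of arbitrary topology.
\end{rem}

Ko-Yao \cite{KY1} asked whether their boundary condition can be weakened to the area condition $H^2da_g\ge H_0^2da_{g_{Eucl}}$. The following elementary example shows that it cannot, which is why we pair area with scalar curvature instead.

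\begin{ex}
Let $B\subset\R^3$ be a smooth strictly convex body other than a ball, so that $\int_{\partial B}H^2>16\pi$. By Moser's theorem, some diffeomorphism from $B$ to the unit ball pulls $H_0^2da_{g_{Eucl}}$ back to $cH^2da$ with a constant $c<1$. The strict inequality survives a small conformal change which makes the scalar curvature of $B$ positive.
\end{ex}

The Main Theorem has consequences for domains, with no assumption of convexity or symmetry, and for closed manifolds.

\begin{cor}\label{domains}
Let $N$ be a compact connected smooth domain in the open hemisphere, and let $(M^4,g)$ be compact, connected and oriented with $R_g\ge12$. Suppose that $f:M\to N$ is area non-increasing, restricts to an orientation preserving isometry $\partial M\to\partial N$, and satisfies $H_{\partial M}\ge H_{\partial N}\circ f$. Then $f$ is an isometry.
\end{cor}

\begin{cor}\label{closed}
Let $(M^4,g)$ be closed, connected and oriented, and let $f:M\to\Sp^4$ have nonzero degree with $R_g\ge12\|\Lambda^2df\|$. If $f$ is transverse to $\Sp^3$ and the boundary of $f^{-1}(\Sp^4_+)$ has $H\ge0$, then $f$ is an isometry up to a constant rescaling of $g$.
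\end{cor}

\begin{rem}
We do not prove Conjecture \ref{conj} in full, even for $n=4$: the mean convexity in Corollary \ref{closed} is essential to our argument. The dimension is used because oriented $3$-manifolds are spin, and in the exponents of Sections \ref{sec:stress} and \ref{sec:momentum}.
\end{rem}

\subsection{Sketch of the Proof}
We do not prescribe the mean curvature in terms of $f$. The map enters only through the bundle $E=f^*T\Sp^4$, whose curvature is bounded by the area dilation. Along $\partial M$ this bundle has a parallel unit section $n_0$, the normal of the equator. Suppose that a smooth section $Y$ minimizes
\[
\int_M\tr P,\qquad P=\big((\nabla Y)^T\nabla Y\big)^{1/2},
\]
subject to $Y=n_0$ on $\partial M$. Then the divergence of the stress tensor $(\tr P)g-P$ is a curvature term of $E$. We read this identity as the momentum constraint of an initial data set, and we look for a hypersurface with
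\[
H_\Sigma=\tr_\Sigma k,\qquad k=P/|Y|.
\]
On the hemisphere, $Y=\sin r\,\partial_r$ and $k=\cot r\,g_0$, and the solutions are the spheres about the pole. In general the degree forces $Y$ to vanish somewhere. Once $k$ is slightly enlarged the zeros are trapped, and there is a stable solution $\Sigma$ homologous to $\partial M$.

The first ingredient is a local comparison estimate (Lemma \ref{algebra}). It shows that the stability inequality of $\Sigma$ dominates the area dilation of the unit section $Y/|Y|$. A spectral flow argument on $\Sigma$ (Lemma \ref{dirac}) then shows that this section has degree zero, which is a contradiction.

The functional has linear growth, so its minimizers may be discontinuous. The second ingredient deals with this. We construct smooth sections for which the error in the momentum constraint is small in $L^{10/7}$ (Proposition \ref{stress}). We then show that such an error can be made \emph{pointwise} small by adding to $k$ a tensor which does not decrease the energy density (Proposition \ref{correction}).

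Several ideas come from earlier work. The Dirac operator was applied on a hypersurface of a non-spin $4$-manifold in \cite{CWXZ}, and spectral flow proofs of Llarull's theorem are given in \cite{LSW,Ba}. The trace norm appears in the boundary conditions of \cite{Br,BBCH,WWZ}. Auxiliary tensors $k$ proportional to $g$ underlie Gromov's $\mu$-bubbles and are used explicitly in \cite{HKKZ}.

\subsection{Organization}
Section \ref{sec:prelim} fixes the setup and recalls the existence of marginally outer trapped hypersurfaces. Section \ref{sec:local} contains the local comparison estimate and the spectral flow argument. We construct the section in Section \ref{sec:stress}, correct the momentum in Section \ref{sec:momentum}, and prove the Main Theorem and its corollaries in Section \ref{sec:proof}. Appendix \ref{app} contains an integral estimate for vector fields.

\section{Preliminaries}\label{sec:prelim}

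\subsection{Symmetric tensors and area dilation}
We identify symmetric $2$-tensors with endomorphisms. In dimension $4$, set
\[
G(k)=(\tr k)g-k,\qquad \sigma(k,k')=\langle G(k),k'\rangle,\qquad \sigma(k)=\sigma(k,k),\qquad \Gamma=\{k:\tr k\ge|k|\}.
\]
The form $\sigma(k)=\frac34(\tr k)^2-|\mathring k|^2$ is Lorentzian, and $\Gamma$ is its future cone. Hence $k\in\Gamma$ if and only if $\sigma(k,k')\ge0$ for all $k'\in\Gamma$. Nonnegative tensors belong to $\Gamma$. Thus for $Q\in\Gamma$, $k\ge0$ and a unit vector $\nu$,
\begin{equation}\label{cone}
\sigma(k+Q)\ge\sigma(k),\qquad \tr_{\nu^\perp}Q=\sigma(Q,\nu\otimes\nu)\ge0,\qquad Q(\nu,\nu)\ge-\tfrac12\tr Q.
\end{equation}
The last inequality follows from $|\mathring Q(\nu,\nu)|\le\frac{\sqrt3}2|\mathring Q|\le\frac34\tr Q$.

For a linear map $A$ with singular values $\mu_i$ we put $\Theta(A)=2\sum_{i<j}\mu_i\mu_j$. We write $\|\cdot\|$ for the operator norm and $|\cdot|$ for the Hilbert-Schmidt norm. Given a unit vector $\nu$ and an orthonormal basis $e_1,e_2,e_3$ of $\nu^\perp$, define
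\[
w_\perp(\nu)^2=\sum_\alpha|df(\nu)\wedge df(e_\alpha)|^2,\qquad
w_\top(\nu)^2=\sum_{\alpha<\beta}|df(e_\alpha)\wedge df(e_\beta)|^2.
\]
The two squares add up to $|\Lambda^2df|^2$, so
\begin{equation}\label{split}
2\sqrt3\,\big(w_\perp(\nu)+w_\top(\nu)\big)\le2\sqrt6\,|\Lambda^2df|\le12\,\|\Lambda^2df\|.
\end{equation}

\subsection{Marginally outer trapped hypersurfaces}
We use the existence theorem for stable marginally outer trapped hypersurfaces, due to Andersson-Metzger \cite{AM} in dimension $3$ and to Eichmair \cite{E1,E2} up to dimension $7$; see also \cite[Section 3]{AEM}. We state it for the initial data set $(g,-k)$, with the stability inequality in the form of Galloway-Schoen \cite{GS}.

\begin{thm}\label{mots}
Let $(\Omega^4,g)$ be compact, connected and oriented, and let $k$ be a smooth symmetric $2$-tensor. Suppose that $\partial\Omega=\partial_+\Omega\sqcup\partial_-\Omega$ with both parts nonempty, and that
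\begin{enumerate}
\item $H>\tr_{\partial\Omega}k$ on $\partial_+\Omega$, for the normal pointing out of $\Omega$;
\item $H<\tr_{\partial\Omega}k$ on $\partial_-\Omega$, for the normal pointing into $\Omega$.
\end{enumerate}
Then there is a smooth closed embedded oriented hypersurface $\Sigma\subset\Omega$, homologous to $\partial_+\Omega$ and with unit normal $\nu$, such that $H_\Sigma=\tr_\Sigma k$ and
\begin{equation}\label{stability}
\int_\Sigma2|\nabla\psi|^2+R_\Sigma\psi^2\ \ge\ \int_\Sigma\big(R_g+\sigma(k)-2|\Div G(k)(\nu)|\big)\psi^2
\end{equation}
for all $\psi\in W^{1,2}(\Sigma)$.
\end{thm}

\subsection{Setup}\label{setup}
The Main Theorem will follow from a comparison theorem.

\begin{thm}\label{comparison}
Let $(M^4,g)$ be compact, connected and oriented with $H\ge0$, and let $f:M\to\Sp^4$ map $\partial M$ to $\Sp^3$. If $R_g>2\sqrt6\,|\Lambda^2df|$ everywhere, then $f|_{\partial M}$ has degree zero.
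\end{thm}

We make two reductions. A small conformal change makes $H>0$. Next, in polar coordinates about the north pole, consider the map $(r,\omega)\mapsto(\phi(r),\omega)$, where $\phi(\pi-r)=\phi(r)$, $\phi(r)=r$ for $r\le\pi/4$, $\phi=\pi/2$ near $\pi/2$, and $0\le\phi'\le1+t$ on $[0,\pi/2]$. It is a smooth $(1+t)$-Lipschitz map $\Sp^4\to\Sp^4_+$ which fixes the equator. We compose $f$ with it for small $t$.

From now until the end of the proof of Theorem \ref{comparison}, we may therefore assume that $H>0$, that $f(M)\subset\Sp^4_+$, and that $f$ maps a neighborhood of $\partial M$ to $\Sp^3$. Let $d$ be the distance to $\partial M$. Choose $t_0>0$ so that the collar $\{d\le2t_0\}$ is mapped to $\Sp^3$ and the level sets of $d$ in it are smooth with $H>0$. Put
\[
M_0=\{d\ge t_0\},\qquad M_1=\{d\ge t_0/2\}.
\]
Let $E=f^*T\Sp^4$, with the pulled back connection. Its curvature $F$ satisfies $\|F(v,v')\|=|df(v)\wedge df(v')|$. The outward normal of $\Sp^4_+$ pulls back to a parallel unit section $n_0$ over the collar.

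Fix an oriented orthonormal trivialization of $T\Sp^4$ over $\Sp^4_+$. Unit sections of $E$ then become maps to the unit sphere of $\R^4$, and have a degree on each closed oriented hypersurface. The outward normal has degree one on the equator by the Poincar\'e-Hopf theorem, so
\begin{equation}\label{degree}
\deg(n_0|_{\partial M})=\deg(f|_{\partial M}).
\end{equation}

\section{Local comparison estimate and spectral flow}\label{sec:local}

We begin with the pointwise inequality which will be applied to $A=\nabla Y$ and $n=Y/|Y|$.

\begin{lem}\label{algebra}
Let $A:V\to W$ be a linear map of $4$-dimensional Euclidean spaces, let $K$ be positive definite on $V$, and suppose that $\theta|Av|\le|Kv|$ for all $v$, where $\theta\ge1$. Let $\nu\in V$ and $n\in W$ be unit vectors, and let $\Pi$ be the orthogonal projection onto $n^\perp$. Then
\[
\sigma(K)-2|G(K)(A^Tn,\nu)|\ \ge\ \Theta(\Pi A|_{\nu^\perp})+(1-\theta^{-1})\sigma(K).
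\]
\end{lem}

\begin{proof}
It suffices to treat $\theta=1$, since we can apply that case to $\theta A$ and divide by $\theta$. Write $A=LK$ with $\|L\|\le1$, and put $z=L^Tn$ and $B=\Pi L$. Then $B^TB\le I-z\otimes z$. Since $\Lambda^2$ is monotone on nonnegative endomorphisms,
\begin{equation}\label{wedge}
|\Lambda^2B\,\xi|^2\le\langle\Lambda^2(I-z\otimes z)\xi,\xi\rangle=|\xi|^2-|\iota_z\xi|^2\qquad\text{for }\xi\in\Lambda^2V.
\end{equation}
Choose orthonormal bases $e_\alpha$ of $\nu^\perp$ and $\bar e_\alpha$ of $n^\perp$ with $\Pi Ae_\alpha=\mu_\alpha\bar e_\alpha$ and $\mu_\alpha\ge0$. For either choice of sign, define an endomorphism of $\Lambda^2V$ by
\[
O\xi=\pm\sum_\alpha\langle\xi,e_\alpha\wedge z\rangle\,e_\alpha\wedge\nu+\sum_{\alpha<\beta}\langle\Lambda^2B\,\xi,\bar e_\alpha\wedge\bar e_\beta\rangle\,e_\alpha\wedge e_\beta.
\]
By \eqref{wedge}, $\|O\|\le1$. As $\Lambda^2K$ is positive, $\tr(O\,\Lambda^2K)\le\tr\Lambda^2K=\frac12\sigma(K)$. On the other hand,
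\begin{align*}
\tr(O\,\Lambda^2K)&=\pm\sum_\alpha\langle Ke_\alpha\wedge K\nu,e_\alpha\wedge z\rangle+\sum_{\alpha<\beta}\mu_\alpha\mu_\beta\\
&=\pm\big((\tr K)\langle Kz,\nu\rangle-\langle K^2z,\nu\rangle\big)+\tfrac12\Theta(\Pi A|_{\nu^\perp}).
\end{align*}
The expression in parentheses is $G(K)(Kz,\nu)$, and $Kz=A^Tn$.
\end{proof}

The term $\Theta$ is exactly what the Dirac operator of a hypersurface requires.

\begin{lem}\label{dirac}
Let $\Sigma$ be a closed oriented Riemannian $3$-manifold, let $f:\Sigma\to\Sp^4_+$, and let $n$ be a smooth unit section of $f^*T\Sp^4$. Suppose that
\begin{equation}\label{spectral}
\int_\Sigma4|\nabla\psi|^2+\big(R_\Sigma-2\sqrt3\,|\Lambda^2df|-\Theta(\nabla n)\big)\psi^2>0
\end{equation}
for every nonzero $\psi\in W^{1,2}(\Sigma)$. Then $\deg n=0$.
\end{lem}

\begin{proof}
Identify $\R^4$ with the quaternions. In our trivialization the Levi-Civita connection of $\Sp^4_+$ has the form $\nabla y=dy+a^+y-ya^-$, where $a^\pm$ are $1$-forms with values in $\operatorname{Im}\mathbb H=\mathfrak{su}(2)$. For such a form $b$, write $\Omega_b=db+b\wedge b$. The curvature of $\nabla$ is $y\mapsto\Omega_{a^+}y-y\Omega_{a^-}$. For imaginary $p$ and $q$, the skew map $y\mapsto py-yq$ rotates two orthogonal planes at the rates $|p|+|q|$ and $\big||p|-|q|\big|$. The curvature of the sphere on $v\wedge v'$ has rates $|v\wedge v'|$ and $0$. Hence $|\Omega_{a^\pm}(v,v')|=\frac12|v\wedge v'|$.

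We construct a path of $SU(2)$-connections $b$ on $\Sigma\times\mathbb C^2$, from $0$ to $n^{-1}dn$, along which
\begin{equation}\label{path}
|\Omega_b(v,v')|\le\tfrac12|df(v)\wedge df(v')|+\tfrac12|\nabla_vn\wedge\nabla_{v'}n|.
\end{equation}
For $t\in[0,1]$ let $f_t$ be the composition of $f$ with $(r,\omega)\mapsto(tr,\omega)$, which is $1$-Lipschitz on $\Sp^4_+$. The connections
\[
b_t^-=f_t^*a^-,\qquad b_t^+=n^{-1}dn+n^{-1}(f_t^*a^+)n
\]
satisfy \eqref{path}, and $b_0^-=0$, $b_0^+=n^{-1}dn$. It remains to join $b_1^-$ to $b_1^+$. Their difference is $\varpi=n^{-1}\nabla n$, and the curvature of $b_1^-+s\varpi$ is
\[
(1-s)\,\Omega_{b_1^-}+s\,\Omega_{b_1^+}-s(1-s)\,\varpi\wedge\varpi.
\]
Since $|[\varpi(v),\varpi(v')]|=2|\nabla_vn\wedge\nabla_{v'}n|$ and $s(1-s)\le\frac14$, the bound \eqref{path} holds for $s\in[0,1]$.

Choose a spin structure on $\Sigma$, and let $D_b$ be the Dirac operator twisted by $b$. Then
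\[
D_b^2=\nabla^*\nabla+\tfrac14R_\Sigma+\sum_{\alpha<\beta}e_\alpha e_\beta\otimes\Omega_b(e_\alpha,e_\beta).
\]
Take for $e_\alpha$ a basis of singular vectors of $\nabla n$. By \eqref{path}, the last term has norm at most $\frac14\big(2\sqrt3|\Lambda^2df|+\Theta(\nabla n)\big)$. If $D_b\Psi=0$, then Kato's inequality and \eqref{spectral} with $\psi=|\Psi|$ give $\Psi=0$. So every operator on the path is invertible, and the spectral flow is zero. By \cite[Section 7]{APS}, the spectral flow is, up to sign, the index of the Dirac operator on $\Sigma\times S^1$ twisted by the $SU(2)$-bundle with clutching function $n$. Up to sign, this index is the second Chern number of the bundle, which is $\pm\deg n$.
\end{proof}

\section{Construction of the stress tensor}\label{sec:stress}

We work in the setting of Section \ref{setup}. The constants $C$ and $C_0$ depend only on the data fixed there.

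\begin{prop}\label{stress}
There is a constant $C_0$ with the following property. For all $\eps\in(0,1)$ and $\kappa>0$ there are a smooth section $Y$ of $E$, a smooth symmetric tensor $K$, and a continuous $1$-form $\cE$ supported in $M_1$, such that
\begin{enumerate}
\item $Y=n_0$ and $\tr_{\partial M}K\le C_0\eps$ on $\partial M$;
\item $K\ge\eps g$, and $(1+\eps)|\nabla_vY|\le|Kv|$ for all $v$;
\item $|(\Div G(K)-\cE)(\nu)|\le\big(\sqrt3\,w_\perp(\nu)+C_0\eps\big)|Y|+\kappa$ for all unit vectors $\nu$;
\item $\|\cE\|_{L^{10/7}}\le\kappa$.
\end{enumerate}
\end{prop}

\subsection{The regularized functional}
Fix $\eps$. For $A\in\operatorname{Hom}(TM,E)$ put
\[
P=(\eps^2g+A^TA)^{1/2},\qquad \ell(A)=\tr P,\qquad U=D\ell(A)=AP^{-1}.
\]
The function $\ell$ is smooth. It is convex, being the trace norm of $v\mapsto(Av,\eps v)$, and $\|U\|\le1$. Its Hessian is bounded: differentiating $P^2=\eps^2g+A^TA$ in an eigenbasis of $P$ gives $|\dot P|\le C|\dot A|$, and $\dot U=(\dot A-U\dot P)P^{-1}$. For a section $Y$ we always take $A=\nabla Y$.

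\begin{lem}\label{bochner}
If $Y$ is smooth on $M_0$ and $Y=n_0$ on $\partial M_0$, then
\[
\int_{M_0}\langle\Div U,\Delta Y\rangle\ge-C\int_{M_0}\big(|\nabla Y|+|Y|\big).
\]
\end{lem}

\begin{proof}
We have $|\nabla\Delta Y-\Delta A|\le C(|A|+|Y|)$. Let $\nu$ be the outward normal. Two integrations by parts give
\[
\int_{M_0}\langle\Div U,\Delta Y\rangle\ge\int_{M_0}\langle\nabla U,\nabla A\rangle-C\int_{M_0}(|A|+|Y|)+\int_{\partial M_0}\big(\langle U\nu,\Delta Y\rangle-\langle U,\nabla_\nu A\rangle\big).
\]
The first integrand is $\sum_jD^2\ell(\nabla_jA,\nabla_jA)\ge0$. Since $n_0$ is parallel, $A$ vanishes on $T\partial M_0$, and so does $U$. The boundary integrand is therefore
\[
\langle U\nu,\Delta Y-\nabla^2_{\nu,\nu}Y\rangle=H\langle U\nu,A\nu\rangle\ge0.\qedhere
\]
\end{proof}

\begin{lem}\label{approx}
There are smooth sections $Y$ on $M_0$, with $Y=n_0$ on $\partial M_0$, for which the $L^{10/7}$ norm of $|\Div U|\,|\nabla Y|$ is arbitrarily small.
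\end{lem}

\begin{proof}
For $\eta\in(0,1)$ consider the strictly convex functional
\[
I(Y)=\int_{M_0}\ell(\nabla Y)+\tfrac\eta2|\nabla Y|^2.
\]
Let $Y_0$ be the harmonic section with boundary value $n_0$. Let $V_m$ be the span of the first $m$ Dirichlet eigensections of $\Delta$, and let $Y_m$ minimize $I$ on $Y_0+V_m$. Since $I(Y_m)\le I(Y_0)\le C$, the Poincar\'e inequality gives $\int(|\nabla Y_m|+|Y_m|)\le C$. The section $\Delta Y_m$ belongs to $V_m$, so it is an admissible variation. By Lemma \ref{bochner},
\[
\eta\int_{M_0}|\Delta Y_m|^2=-\int_{M_0}\langle\Div U_m,\Delta Y_m\rangle\le C.
\]
A subsequence converges weakly in $W^{2,2}$ to the minimizer $Y$ of $I$ on $Y_0+W_0^{1,2}$, and
\begin{equation}\label{EL}
\Div U=-\eta\Delta Y,\qquad \|Y\|_{W^{2,2}}\le C\eta^{-1/2}.
\end{equation}

Fiberwise projection onto the unit ball does not increase $A^TA$, so it does not increase $I$. By uniqueness, $|Y|\le1$. The Gagliardo-Nirenberg inequality gives
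\[
\|\nabla Y\|_{L^4}\le C\|Y\|_{L^\infty}^{1/2}\|Y\|_{W^{2,2}}^{1/2}\le C\eta^{-1/4}.
\]
Since $\|U\|\le1$, the $W^{1,p}$ estimate for the Dirichlet problem \eqref{EL} gives $\|\nabla Y\|_{L^{20}}\le C\eta^{-1}$. By H\"older's inequality,
\[
\|\nabla Y\|_{L^5}\le\|\nabla Y\|_{L^4}^{3/4}\|\nabla Y\|_{L^{20}}^{1/4}\le C\eta^{-7/16},
\]
and hence
\[
\big\||\Div U|\,|\nabla Y|\big\|_{L^{10/7}}\le\eta\|\Delta Y\|_{L^2}\|\nabla Y\|_{L^5}\le C\eta^{1/16}.
\]

Fix $\eta$ small. To obtain a smooth section, choose smooth $\tilde U_j\to U$ in $W^{1,2}\cap L^5$, and solve $\eta\Delta\tilde Y_j=-\Div\tilde U_j$ with boundary value $n_0$. Then $\tilde Y_j$ is smooth and converges to $Y$ in $W^{2,2}\cap W^{1,5}$. Since $D^2\ell$ is bounded and continuous, $\Div D\ell(\nabla\tilde Y_j)\to\Div U$ in $L^2$. So $\tilde Y_j$ has the required property for large $j$.
\end{proof}

\subsection{Proof of Proposition \ref{stress}}
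Take $Y$ from Lemma \ref{approx}, and define on $M_0$
\[
K=P+(\eps g-\eps^2P^{-1})+\tfrac13\eps^2(\tr P^{-1})g.
\]
This tensor commutes with $P$, and $K\ge P\ge\eps g$. Hence $|\nabla_vY|\le|Pv|\le|Kv|$. Since $A^TU=P-\eps^2P^{-1}$,
\[
G(K)=G(P)+\eps^2P^{-1}+3\eps g=(\ell(A)+3\eps)g-A^TU.
\]
Using $\nabla_v\ell(A)=\langle U,\nabla_vA\rangle$ and commuting derivatives, we obtain
\begin{equation}\label{div}
\Div G(K)(v)=J(v)-\langle\Div U,\nabla_vY\rangle,\qquad J(v)=\sum_i\langle Ue_i,F(v,e_i)Y\rangle.
\end{equation}
Here $|J(\nu)|\le\sqrt3\,w_\perp(\nu)|Y|$ for unit $\nu$. Also $J=0$ on $\partial M_0$, because $Fn_0=0$. The last term in the formula for $\Div G(K)$ is as small as we wish in $L^{10/7}$.

We now extend these objects to $M$. Write $g=dt^2+h_t$ on $M\setminus M_0$, where $t\in[0,t_0]$ is the distance to $M_0$, and set $Y=n_0$ there. On $\partial M_0$ we have $P=\eps h_0+p\,dt^2$ with $p\ge\eps$, so
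\[
G(K)=\alpha h_0+\beta\,dt^2,\qquad \alpha=6\eps+p\ge7\eps,\qquad \beta=6\eps+\eps^2/p\in[6\eps,7\eps].
\]
Extend $\alpha$ and $\beta$ independently of $t$. Let $\zeta(t)$ be a cutoff with values in $[0,1]$, equal to $1$ near $0$ and supported in a short interval. Define $K$ and $J$ on $M\setminus M_0$ by
\[
G(K)=\alpha_th_t+\beta\,dt^2,\qquad \alpha_t=\zeta\alpha+7\eps(1-\zeta),\qquad J=(1-\zeta)H_t(\beta-7\eps)\,dt,
\]
where $H_t$ is the mean curvature of the level set. The eigenvalues of $K$ there are $\beta/3$ (three times) and $\alpha_t-2\beta/3$. Thus $K\ge\eps g$ and $\tr_{\partial M}K\le7\eps$. Moreover $|J|\le C\eps=C\eps|Y|$, and
\[
\Div G(K)-J=\zeta\,\big(d\alpha+H_t(\beta-\alpha)\,dt\big).
\]
This is small in $L^{10/7}$ if the support of $\zeta$ is short enough.

The form $J$ is now continuous on $M$. The fields $Y$ and $K$ are Lipschitz, and smooth away from $\partial M_0$. Mollify them in a small neighborhood of $\partial M_0$, using a partition of unity. This changes $Y$ by $o(1)$ in $C^0$, and $K$ by $o(1)$ in $C^0\cap W^{1,10/7}$. Since $K$ is continuous and the condition $|Av|\le|Kv|$ is convex in $A$, the new fields satisfy $|\nabla_vY|\le(1+o(1))|Kv|$. Finally, multiply $K$ and $J$ by $1+2\eps$, and put $\cE=\Div G(K)-J$. This form is continuous and supported in $M_1$, and (1)--(4) hold. \qed

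\section{Correction of the momentum}\label{sec:momentum}

An error which is small in $L^{10/7}(M)$ need not be small on a hypersurface, so we have to remove it before applying Theorem \ref{mots}. A model for the correction is $Q=\nabla^2\log|x|$ on $\R^4\setminus\{0\}$, which lies in $\Gamma$ and has $\Div G(Q)=0$.

\begin{prop}\label{correction}
For every $\delta>0$ there is $\kappa_0>0$ with the following property. If $\cE$ is a continuous $1$-form supported in $M_1$ and $\|\cE\|_{L^{10/7}}\le\kappa_0$, then there is a smooth tensor $Q$ on $M$ with values in $\Gamma$ such that
\[
|\Div G(Q)+\cE|<\delta\quad\text{on }M,\qquad |Q|<\delta\quad\text{on }\partial M.
\]
\end{prop}

\begin{proof}
Give $C^0(M;T^*M)\times C^0(\partial M;\operatorname{Sym}^2T^*M)$ the maximum of the two sup norms. The pairs $(\Div G(Q),Q|_{\partial M})$, with $Q$ smooth and $\Gamma$-valued, form a convex cone. Suppose that $(-\cE,0)$ has distance at least $\delta$ from it. By the Hahn-Banach theorem, there is a functional of norm one which is nonpositive on the cone and at least $\delta$ at $(-\cE,0)$. Its first component is a vector valued measure $Z$ of mass at most one. It satisfies
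\begin{equation}\label{dual}
\int\Div G(Q)(Z)\le0
\end{equation}
for all smooth $\Gamma$-valued $Q$ with compact support in the interior of $M$. By Lemma \ref{expanding}, $\|Z\|_{L^{10/3}(M_1)}\le C$, where $C$ depends only on $M$, $g$ and $M_1$. Therefore
\[
\delta\le-\int\cE(Z)\le C\|\cE\|_{L^{10/7}}\le C\kappa_0,
\]
which is impossible if $\kappa_0<\delta/C$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{Comparison}
\begin{proof}[Proof of Theorem \ref{comparison}]
Suppose that the degree is nonzero, and make the reductions of Section \ref{setup}. Choose $\delta\in(0,1)$ with
\[
R_g\ge2\sqrt6\,|\Lambda^2df|+6\delta\quad\text{on }M,\qquad H>4\delta\quad\text{on }\partial M,
\]
and let $\kappa_0$ be given by Proposition \ref{correction}. Choose $\eps\in(0,1)$ with $C_0\eps\le\delta$, and put
\[
\theta=1+\eps/2,\qquad \gamma=12\eps^2(1-\theta^{-1}),\qquad C_1=\sqrt3\max|\Lambda^2df|+2.
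\]

\textbf{Step 1: The tensor $k$.} The trivialization of $E$ turns each $y\in\R^4$ into a section with $|\nabla y|\le C|y|$. Choose $s\in(0,\frac12)$ so small that
\begin{equation}\label{choice}
\frac1{1+\eps}+\frac{Cs}{\eps}\le\frac1\theta,\qquad 2C_1^2s^2\le\gamma\delta.
\end{equation}
Take $Y$, $K$ and $\cE$ from Proposition \ref{stress}, with $\kappa\le s$. For $|y|\le s$, property (2) and \eqref{choice} give
\begin{equation}\label{dominate}
\theta|\nabla_v(Y-y)|\le|Kv|.
\end{equation}
The average of $|z-y|^{-10/7}$ over $|y|\le s$ is at most $Cs^{-10/7}$, uniformly in $z\in\R^4$. By the theorems of Fubini and Sard, there is a regular value $y$ of $Y:M\to\R^4$ with $|y|\le s$ such that $\rho=|Y-y|$ satisfies
\[
\|\cE/\rho\|_{L^{10/7}}\le C\kappa/s.
\]
We choose $\kappa$ so that $C\kappa/s\le\kappa_0$, and then $\tau>0$ so that $4\tau\max|\cE|\le\gamma$. Let $Q$ be given by Proposition \ref{correction} for the continuous form $\cE/(\rho+\tau)$. Away from the finitely many zeros of $\rho$, define
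\[
n=(Y-y)/\rho,\qquad k=K/\rho+Q.
\]

\textbf{Step 2: The energy inequality.} We claim that for every unit vector $\nu$,
\begin{equation}\label{energy}
R_g+\sigma(k)-2|\Div G(k)(\nu)|\ \ge\ 2\sqrt3\,w_\top(\nu)+\Theta(\nabla n|_{\nu^\perp})+\delta.
\end{equation}
We decompose
\[
\Div G(k)=-\frac{G(K)(\nabla\rho,\cdot)}{\rho^2}+\frac{\Div G(K)-\cE}{\rho}+\frac{\tau\,\cE}{\rho(\rho+\tau)}+\Big(\frac{\cE}{\rho+\tau}+\Div G(Q)\Big).
\]
By property (3) and $|Y|\le\rho+s$, the second term evaluated on $\nu$ is at most $\sqrt3\,w_\perp(\nu)+\delta+C_1s/\rho$ in absolute value. The third is bounded by $\gamma/(4\rho^2)$, and the fourth by $\delta$. By \eqref{choice}, $2C_1s/\rho\le\gamma/(2\rho^2)+\delta$. Hence
\begin{equation}\label{J}
2|\Div G(k)(\nu)|\le\frac{2|G(K)(\nabla\rho,\nu)|+\gamma}{\rho^2}+2\sqrt3\,w_\perp(\nu)+5\delta.
\end{equation}
Now apply Lemma \ref{algebra} to $A=\nabla(Y-y)$, using \eqref{dominate}. We have $A^Tn=\nabla\rho$, $\Pi A=\rho\nabla n$, and $\sigma(K)\ge12\eps^2$. Together with \eqref{cone}, this gives
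\begin{equation}\label{mu}
\sigma(k)\ge\frac{\sigma(K)}{\rho^2}\ge\frac{2|G(K)(\nabla\rho,\nu)|+\gamma}{\rho^2}+\Theta(\nabla n|_{\nu^\perp}).
\end{equation}
The claim follows from \eqref{J}, \eqref{mu} and \eqref{split}.

\textbf{Step 3: Barriers.} On $\partial M$ we have $\rho\ge\frac12$, so
\[
\tr_{\partial M}k\le2C_0\eps+\sqrt3\,\delta<H.
\]
On $\partial M$ the section $n$ is homotopic to $n_0$, so it has nonzero degree by \eqref{degree}. Therefore $\rho$ has at least one zero.

In normal coordinates at a zero, let $K_0$ and $A_0$ be the values of $K$ and $\nabla(Y-y)$ at the origin. The map $A_0$ is invertible. The ellipsoid $S_r=\{\langle K_0x,x\rangle=r^2\}$, with the normal pointing away from the origin, has mean curvature
\[
H_{S_r}=\frac{\tr_{S_r}K_0}{|K_0x|}+O(1)\qquad\text{as }r\to0.
\]
By \eqref{cone} and \eqref{dominate},
\[
\tr_{S_r}k\ge\frac{\tr_{S_r}K_0}{|A_0x|}+O(1)\ge\theta\,\frac{\tr_{S_r}K_0}{|K_0x|}+O(1).
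\]
The quotient is comparable to $1/r$ and $\theta>1$, so $H_{S_r}<\tr_{S_r}k$ for small $r$.

\textbf{Step 4: Conclusion.} Let $\Omega$ be the complement in $M$ of the small solid ellipsoids about the zeros. Theorem \ref{mots} gives a hypersurface $\Sigma\subset\Omega$ homologous to $\partial M$. Since $n$ is smooth on $\Omega$, its degree on $\Sigma$ is nonzero. But \eqref{stability} and \eqref{energy} imply \eqref{spectral} for $f|_\Sigma$ and $n|_\Sigma$, and this contradicts Lemma \ref{dirac}.
\end{proof}

\subsection{Rigidity}
Put $V=R_g-2\sqrt6\,|\Lambda^2df|$, and define
\[
\lambda(g,f)=\inf\Big\{\int_M\big(6|\nabla u|^2+Vu^2\big)+2\int_{\partial M}Hu^2\ :\ \int_Mu^2=1\Big\}.
\]

\begin{lem}\label{eigen}
Let $M^4$ be compact, connected and oriented, and let $f:M\to\Sp^4$ map $\partial M$ to $\Sp^3$ with nonzero degree. Then $\lambda(g,f)\le0$ for every metric $g$.
\end{lem}

\begin{proof}
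Suppose that $\lambda(g,f)>0$, and choose a smooth function $V'\le V$ uniformly close to $V$. Then there are $u>0$ and $\lambda'>0$ with $-6\Delta u+V'u=\lambda'u$ on $M$ and $3\partial_\nu u+Hu=0$ on $\partial M$. The metric $g'=u^2g$ has minimal boundary, and
\[
R_{g'}=u^{-2}(R_g-V'+\lambda')>2\sqrt6\,u^{-2}|\Lambda^2df|_g=2\sqrt6\,|\Lambda^2df|_{g'}.
\]
This contradicts Theorem \ref{comparison}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By \eqref{split}, $V\ge0$. Since $H\ge0$, Lemma \ref{eigen} gives $V\equiv0$ and $H\equiv0$. Thus $R_g=12\|\Lambda^2df\|=2\sqrt6|\Lambda^2df|$, so all six products of two singular values of $df$ are equal to $R_g/12$.

Put $u=\sqrt{R_g/12}$. The open set $\{u>0\}$ is nonempty because the degree is nonzero, and $f^*g_0=u^2g$ on it. The conformal change formula gives $-6\Delta u+R_gu=12u^3$ there, that is, $\Delta u=0$. At boundary points of $M$ in this set, $\partial M$ is minimal for both $g$ and $u^2g$, so $\partial_\nu u=0$. By the strong maximum principle and the Hopf lemma, the set where $u$ attains its maximum is open. Hence $u$ is a positive constant.

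After rescaling, $f$ is a local isometry and $\partial M$ is totally geodesic. By reflection in the equator, $f$ extends to a local isometry from the double of $M$ to $\Sp^4$. This is a covering map, hence an isometry, and so $f$ maps $M$ isometrically onto a hemisphere. If $R_g\ge12$ and $\|\Lambda^2df\|\le1$, then $u=1$ and no rescaling is needed.
\end{proof}

\subsection{Domains and closed manifolds}

\begin{proof}[Proof of Corollary \ref{domains}]
Glue $M$ to the closure of $\Sp^4_+\setminus N$ along $f$, and extend $f$ by the identity. The result is a connected oriented manifold with boundary $\Sp^3$, together with a Lipschitz map to $\Sp^4_+$. Since $H_{\partial M}\ge H_{\partial N}\circ f$, Miao's smoothing \cite[Section 3]{Mi} gives metrics $g_j$ which converge uniformly to the glued metric, agree with it outside shrinking neighborhoods of the seam, and have scalar curvature uniformly bounded below. Smooth the map in the same neighborhoods, keeping its derivative uniformly bounded.

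The corresponding functions $V_j$ are uniformly bounded below. Outside sets whose volume tends to zero, they equal $V\ge0$ on $M$ and $0$ on $\Sp^4_+\setminus N$. If $V\not\equiv0$, the Sobolev inequality gives $\lambda(g_j,f_j)>0$ for large $j$, contrary to Lemma \ref{eigen}. So $V\equiv0$. All products of two singular values of $df$ are then equal to $1$, and $f$ is a local isometry. It maps the interior to the interior, so it is a covering of $N$. It has one sheet because it is bijective on the boundary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Some component of $f^{-1}(\Sp^4_+)$ has nonzero degree. By the Main Theorem, $f$ maps it onto $\Sp^4_+$ by a homothety. The closure of its complement in $M$ is connected, and has a totally geodesic boundary which is mapped to $\Sp^3$ with degree $\pm1$. By the Main Theorem again, $f$ maps it onto a hemisphere by a homothety. The two scaling factors agree on the common boundary, and the two hemispheres are opposite because $\deg f\ne0$.
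\end{proof}

\appendix
\section{An integral estimate for vector fields}\label{app}

For gradient fields in $\R^4$, the following lemma is contained in the estimates of Trudinger-Wang \cite{TW} for $2$-convex functions. For general vector fields, we combine their use of the $p$-Laplacian with the directional argument of Strauss \cite{St}.

\begin{lem}\label{expanding}
Let $M_1$ be a compact subset of the interior of $(M^4,g)$. Let $Z$ be a vector valued measure of mass at most one which satisfies \eqref{dual} for all smooth $\Gamma$-valued $Q$ with compact support in the interior. Then $Z\in L^{10/3}(M_1)$, with norm bounded in terms of $M$, $g$ and $M_1$.
\end{lem}

\begin{proof}
Regard $Z$ as a distributional $1$-form, and let $e$ be the symmetric part of $\nabla Z$. Condition \eqref{dual} says that $\int\sigma(e,Q)\ge0$. Since $\Gamma$ has nonempty interior, $e$ is a Radon measure. Since $\Gamma$ is self-dual for $\sigma$, the density of $e$ with respect to $|e|$ lies in $\Gamma$.

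On $\R^4$ consider the closed convex cone
\[
\Gamma'=\big\{e:\ \tr e+\tfrac32e(v,v)\ge\tfrac18|e|\ \text{ for all }|v|\le1\big\}.
\]
By \eqref{cone}, the elements of the Euclidean cone $\Gamma$ satisfy this inequality with $\frac14$ in place of $\frac18$. So we can cover $M_1$ by finitely many coordinate balls in which the cones $\Gamma$ of the metric $g$ are contained in $\Gamma'$. We work in one of them, with Euclidean norms and derivatives.

We claim that for $1\le\beta\le\frac52$ and concentric balls $B'\Subset B$,
\begin{equation}\label{gain}
\|Z\|_{L^{4\beta/3}(B')}\le C\Lambda,\qquad \Lambda=\|Z\|_{L^\beta(B)}.
\end{equation}
For $\beta=1$, $\Lambda$ denotes the mass. The lemma follows by applying \eqref{gain} successively with $\beta=1,\frac43,\frac{16}9,\frac{64}{27},\frac52$.

Choose $B'\Subset B''\Subset B'''\Subset B$, and let $X$ be a mollification of $Z$ at a small scale. On $B'''$ the symmetric part of its derivative has the form $\partial^{\rm sym}X=\tilde e+h$. Here $\tilde e$ is the mollification of $e$ and takes values in $\Gamma'$, while $h$ comes from the Christoffel symbols. Both $X$ and $h$ have $L^\beta(B''')$ norm at most $C\Lambda$. With $\hat X=X/|X|$, and since $0\le\beta-1\le\frac32$,
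\[
\Div(|X|^{\beta-1}X)=|X|^{\beta-1}\big(\tr\partial^{\rm sym}X+(\beta-1)\,\partial^{\rm sym}X(\hat X,\hat X)\big)\ge|X|^{\beta-1}\big(\tfrac18|\tilde e|-C|h|\big).
\]
Integrating against a cutoff and using H\"older's inequality, we obtain
\begin{equation}\label{weighted}
\int_{B''}|X|^{\beta-1}|\partial^{\rm sym}X|\le C\Lambda^\beta.
\end{equation}

Let $\varphi\ge0$ be a cutoff supported in $B''$ and equal to $1$ on $B'$. For a unit vector $v$, put
\[
m_v(x)=\int_\R\big|\partial_v\big(\varphi\,|\langle X,v\rangle|^\beta\big)\big|(x+tv)\,dt.
\]
Then $m_v$ is constant in the direction $v$, and $\varphi|\langle X,v\rangle|^\beta\le m_v$. Since $\partial_v\langle X,v\rangle=\partial^{\rm sym}X(v,v)$, estimate \eqref{weighted} gives $\|m_v\|_{L^1(v^\perp)}\le C\Lambda^\beta$.

Fix seven unit vectors, any four of which are linearly independent. There is $c>0$ such that every $z\in\R^4$ satisfies $|\langle z,v\rangle|\ge c|z|$ for at least four of them. Hence
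\[
(\varphi|X|^\beta)^{4/3}\le C\sum_{I}\prod_{v\in I}m_v^{1/3},
\]
where $I$ runs over the subsets with four elements. By the Loomis-Whitney inequality in the basis $I$, each product has integral at most $C\Lambda^{4\beta/3}$. Letting the scale of mollification tend to zero proves \eqref{gain}.
\end{proof}

\end{document}
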